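\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{conj}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Gal}{\textup{Gal}}
\newcommand{\Hom}{\textup{Hom}}
\newcommand{\Cl}{\textup{Cl}_p}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Al}{\mathcal{A}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\lra}{\longrightarrow}

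\begin{document}
\title{Prescribed $p$-class groups in number fields of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and $A$ a finite abelian $p$-group of rank $r$ and exponent $p^k$. The published general constructions of a number field with $p$-class group $A$ need degree at least $p^k$. We prove that degree $O_p(k)$ suffices, whatever the rank, and that the degree may be bounded in terms of $p$ alone once $r\geq (p-1)k-1$. Under a hypothesis on $p$ which holds for all $p\leq 37$, these groups already occur in degree $p$. In particular, all but finitely many abelian $3$-groups of any given exponent are $3$-class groups of infinitely many totally real cubic fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the inverse problem for $p$-class groups when the degree of the number field is required to stay small.

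It is not known whether every finite abelian group is the class group of a number field. The problem becomes tractable if one prescribes only the Sylow $p$-subgroup. Heuristics of Cohen--Lenstra type then suggest that fields of one fixed degree should account for every finite abelian $p$-group, but the available constructions are far from this.

Gerth \cite{gerth} realized the elementary abelian $p$-groups with cyclic fields of degree $p$. Yahagi \cite{yahagi} realized every finite abelian $p$-group $A$, with fields whose degree is at least the exponent $p^k$ of $A$. Ozaki \cite{ozaki} showed that every finite $p$-group is the Galois group of a $p$-class field tower. The degree in his theorem was bounded by Hajir, Maire and Ramakrishna \cite{hmr}, and the bound was improved by Kim \cite{kim}. For a group with abelianization $A$, both bounds exceed $p^k$.

In fixed degree, the deepest results are those of Smith \cite{smith1,smith2} and of Koymans and Pagano \cite{kp}. They determine the distribution of the $p$-class groups of cyclic fields of degree $p$, once the part given by genus theory is removed. The rank of that part tends to infinity for almost all such fields, so these theorems do not produce a given group as the whole $p$-class group. Nor can cyclic fields of degree $p$ suffice for odd $p$. Their $p$-class groups are $\ZZ_p[\mu_p]$-modules, which excludes $(\ZZ/p^2)^r$ unless $p-1$ divides $r$.

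We work with non-Galois extensions of degree $p$, and we construct a field together with its Hilbert $p$-class field. In \S\ref{sec:tame} we turn the problem into a finite system of equations in a group of affine transformations. The equations depend on the ramified primes. Chebotarev's theorem gives access to the terms which are multilinear in these primes, but not to those in which a prime is repeated. In \S\ref{sec:primes} we choose many candidates for each ramified prime, in such a way that the multilinear terms vary like a random function. The other terms depend on fewer primes, and so for some choice of candidates the two kinds cancel. The class groups are computed in \S\ref{sec:applications}.

The idea of playing a random multilinear term against terms in fewer variables, on a grid of primes, is Smith's \cite{smith1}. Here no ramified primes can be set aside to serve as the grid, because they would enlarge the class group. We therefore vary the same primes in many independent directions, and we solve the equations attached to all of them and to the units. The use of a base field with many units goes back to Ozaki \cite{ozaki}. Pairs of auxiliary primes are used much as in \cite{klr}, and the algebras of \S\ref{sec:reduced} are variants of those of Milnor \cite{milnor}.

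\subsection{Notation}\label{notation}
Throughout, $p$ is an odd prime and $\Cl(K)$ is the Sylow $p$-subgroup of the class group of a number field $K$. We fix a non-trivial group
$$A=\bigoplus_{i=1}^r\ZZ/p^{k_i},\qquad k_i\geq1,\qquad k=\max_i k_i.$$
We write $[l]=\{1,\dots,l\}$, and $\Phi$ denotes the Frattini subgroup.

We also fix number fields $F\subset E$ and an integer $s\geq0$ such that:
\begin{enumerate}
\item $F$ is totally real of degree $n$, and $\Cl(F)=0$;
\item $E$ is totally real, $E/F$ is cyclic of degree $p-1$ with group $\Delta$, and $[E(\mu_p):E]=p-1$;
\item $\Cl(E)$ is generated over $\ZZ_p[\Delta]$ by classes $\mathfrak c_1,\dots,\mathfrak c_s$, and $s\leq n-1$.
\end{enumerate}
Hypothesis (2) lets us descend from $\ZZ_p[\mu_p]$-modules to $\ZZ_p$-modules. Hypothesis (3) says that $E$ has enough units. We check in \S\ref{sec:applications} that such fields exist for every $p$.

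\subsection{Statement of main results}
\begin{thma}
For every odd prime $p$ there is a constant $C_p$ such that every non-trivial finite abelian $p$-group, of rank $r$ and exponent $p^k$, is the $p$-class group of infinitely many totally real fields of degree at most
$$C_p\cdot\max\{1,\,(p-1)k-r\}.$$
\end{thma}

Thus the degree is at most logarithmic in the exponent. Moreover one bound, independent of $k$, serves for all but finitely many groups of each exponent $p^k$.

\begin{thmb}
Suppose there is a real cyclic field of degree $p-1$, unramified at $p$, whose class number is prime to $p$. This holds for every odd $p\leq37$. Then every finite abelian $p$-group of exponent $p^k>1$ and rank $r\geq(p-1)k-1$ is the $p$-class group of infinitely many totally real fields of degree $p$.
\end{thmb}

For example, $(\ZZ/3^k)^r$ is the $3$-class group of infinitely many totally real cubic fields whenever $r\geq 2k-1$. One expects that no condition on the rank is needed:

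\begin{conj}
Every finite abelian $p$-group is the $p$-class group of infinitely many number fields of degree $p$.
\end{conj}

We do not prove this in full. For the primes covered by Theorem B, finitely many groups of each exponent are left open. Our method needs $(p-1)k+1$ totally ramified primes, and in bounded degree these force a large rank by genus theory. The prime $2$ is excluded because Lemma~\ref{kummer} fails for it.

\section{Tame Galois groups and their relations}\label{sec:tame}

\subsection{Weights and marked primes}
Let $\Omega$ and $E(p)\subset\Omega$ be the maximal pro-$p$ extensions of $E(\mu_p)$ and $E$. Put $\GG=\Gal(E(p)/E)$, and let $\GG_v$ be the decomposition group of a prime $v$ of $\Omega$. Fix a primitive $p$-th root of unity $\zeta$.

By (2) and the Schur--Zassenhaus theorem there is $\theta\in\Gal(\Omega/F)$, of order $p-1$, which restricts to a generator of $\Delta$ and satisfies $\theta\zeta=\zeta^\omega$ for some $\omega\in\ZZ_p^\times$ of order $p-1$. We identify $\Delta$ with $\langle\theta\rangle$, which acts on Galois groups by conjugation. An element $x$ of a pro-$p$ group with $\Delta$-action has \emph{weight} $m\in\ZZ/(p-1)$ if $\theta x=x^{\omega^m}$.

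\begin{lemma}\label{lifting}
Let $Q\to Q'$ be an equivariant surjection of pro-$p$ groups with $\Delta$-action. Every equivariant homomorphism to $Q'$ from a free pro-$p$ group $\FF$ with $\Delta$-action lifts equivariantly to $Q$. In particular, elements of weight $m$ lift to elements of weight $m$.
\end{lemma}
\begin{proof}
Since $\textup{cd}_p(\FF\rtimes\Delta)\leq1$, the map $\FF\rtimes\Delta\to Q'\rtimes\Delta$ lifts to $Q\rtimes\Delta$. By Schur--Zassenhaus, a conjugate of the lift under $\ker(Q\to Q')$ is the identity on $\Delta$.
\end{proof}

\begin{lemma}\label{kummer}
If $E\subset L\subset E(p)$, then $L^\times/p\to E(p)(\mu_p)^\times/p$ is injective.
\end{lemma}
\begin{proof}
The kernel is $H^1(\Gal(E(p)(\mu_p)/L),\mu_p)$. It vanishes because the Galois group has a central subgroup $\Fp^\times$ which fixes no non-trivial element of $\mu_p$.
\end{proof}

For $L/E$ finite and a finite set $S$ of primes of $E$, let $L(S)\subset L^\times/p$ be the finite group of classes whose valuations are divisible by $p$ at all primes not above $S$. Suppose $L\subset E(p)$ is Galois over $F$ and $S$ is $\Delta$-stable, and put $L^\sharp=L(\mu_p,L(S)^{1/p})$. Lemma~\ref{kummer} and the choice of $\zeta$ give an exact sequence of groups with $\Delta$-action
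\begin{equation}\label{eq:kummer}
0\to\Hom(L(S),\Fp)\to\Gal(L^\sharp/E(\mu_p))\to\Gal(L/E)\to1 .
\end{equation}
Here a linear form $\kappa$ has weight $0$ exactly when $\kappa(\theta\alpha)=\omega\kappa(\alpha)$ for all $\alpha$. We call such forms \emph{admissible}. An admissible form on a $\Delta$-submodule extends to an admissible form on $L(S)$.

\begin{define}
Let $y\nmid p$ be a finite prime of $\Omega$ which is unramified in $E/F$, and let $D$ be its decomposition group in $\Gal(\Omega/F)$. We call $y$ a \emph{split marked prime} if $D\subset\Gal(\Omega/E(\mu_p))$. We call it an \emph{inert marked prime} if $D$ is generated by $\theta$ and a subgroup of $\Gal(\Omega/E(\mu_p))$.

In both cases we choose a Frobenius element $\sigma_y$ over $E$, of weight $0$ if $y$ is inert. We also choose a generator $\tau_y$ of the inertia group which multiplies a $p$-th root of a uniformizer of $E$ at $y$ by $\zeta$. If $y$ is inert, $\tau_y$ has weight $1$.
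\end{define}

Sets of marked primes are always taken over distinct primes of $F$. Such a set also stands for the set of all primes of $E$ above these primes of $F$.

If $y\notin S$ splits completely in $L/E$ and $\alpha\in L(S)$, define $(\alpha/y)\in\Fp$ by $\sigma_y(\alpha^{1/p})=\zeta^{(\alpha/y)}\alpha^{1/p}$. We normalize local reciprocity so that uniformizers map to Frobenius elements. Modulo $p$-th powers, it then sends $\alpha$ to $\tau_y^{-(\alpha/y)}$.

\begin{lemma}\label{cebotarev}
Let $E(\mu_p)\subset\Omega'\subset\Omega$ with $\Omega'/F$ finite Galois, and let $\gamma\in\Gal(\Omega'/E(\mu_p))$. Infinitely many primes of $F$ lie below a split marked prime $y$ with $\sigma_y|_{\Omega'}=\gamma$. If $\gamma$ has weight $0$, the same is true for inert marked primes.
\end{lemma}
\begin{proof}
The first statement is Chebotarev's theorem. For the second, choose a Frobenius element $\varphi\in\Gal(\Omega/F)$ restricting to $\theta\gamma^{1/(p-1)}$. The prime-to-$p$ part of $\varphi$ restricts to $\theta$. By Schur--Zassenhaus we may assume, after conjugating by $\Gal(\Omega/\Omega')$, that it equals $\theta$. Take $\sigma_y=\varphi^{p-1}$.
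\end{proof}

\subsection{A presentation}
By Lemmas~\ref{kummer} and~\ref{cebotarev} we may fix a finite set $\Sigma$ of split marked primes with two properties. Its primes generate $\Cl(E)$, and no non-trivial element of $E(\emptyset)$ is a local $p$-th power at all of them. Put $W=E(\Sigma)$. Then $W$ embeds in $\prod_{v\in\Sigma}E_v^\times/p$.

Let $Y$ be a finite set of marked primes disjoint from $\Sigma$. Let $P$ be the largest quotient of $\GG$ unramified outside $\Sigma\cup Y$. Let $\FF_Y$ be the free pro-$p$ group on symbols $\hat\tau_y$ ($y\in\Sigma\cup Y$) and $\hat\sigma_y$ ($y\in\Sigma$), together with their formal $\Delta$-conjugates when $y$ is split. For inert $y$ we give $\hat\tau_y$ weight $1$. There is an evident equivariant map $\FF_Y\to P$.

Local reciprocity identifies $\FF_Y/\Phi(\FF_Y)$ with $\prod_{\Sigma}E_v^\times/p\times\prod_Y\mathcal O_v^\times/p$. Class field theory then gives an exact sequence
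$$0\lra W\lra\FF_Y/\Phi(\FF_Y)\lra P/\Phi(P)\lra0 .$$
In particular $\FF_Y\to P$ is onto. Let $\UU$ be a basis of $W$ consisting of eigenvectors of $\theta$. Using Lemma~\ref{lifting}, choose:
\begin{itemize}
\item for $y\in Y$, a lift $\hat\sigma_y\in\FF_Y$ of $\sigma_y$, of weight $0$ if $y$ is inert;
\item for $u\in\UU$, a lift $w_u\in\ker(\FF_Y\to P)$ of $u$, of the same weight as $u$.
\end{itemize}
We write $\mathbf Ny$ for the norm of the prime of $E$ below $y$. It is $1$ modulo $p$.

\begin{prop}\label{presentation}
The kernel of $\FF_Y\to P$ is normally generated by the $w_u$ and the $\Delta$-conjugates of the tame relations $\hat\sigma_y\hat\tau_y\hat\sigma_y^{-1}\hat\tau_y^{-\mathbf Ny}$, for $y\in\Sigma\cup Y$.
\end{prop}
\begin{proof}
By \cite[Theorem 11.3]{koch}, the kernel of the localization map on $H^2(P,\Fp)$ at $\Sigma\cup Y$ embeds in the dual of the group of elements of $E(\emptyset)$ which are local $p$-th powers at $\Sigma\cup Y$. It is therefore zero.

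Let $P_1$ be the quotient of $\FF_Y$ by the tame relations, and put $Q=\ker(P_1\to P)$. The maps from the local Galois groups to $P$ lift to $P_1$, so $H^2(P,\Fp)\to H^2(P_1,\Fp)$ is injective. By the five-term sequence, $Q/Q^p[Q,P_1]$ embeds in $P_1/\Phi(P_1)=\FF_Y/\Phi(\FF_Y)$. Its image is $W$, so the $w_u$ normally generate $Q$.
\end{proof}

\subsection{The group to be realized}\label{sec:target}
From now on we assume that
\begin{equation}\label{eq:hyp}
r+n-s\geq(p-1)k .
\end{equation}
Put $c=(p-1)k$ and $t=r+n-s+1$. Then $t\geq c+1$ and $t\geq r+2$.

Let $R=\ZZ_p[\zeta]$, with $\theta\zeta=\zeta^\omega$, and let $\pp$ be its maximal ideal. Define
$$M=\bigoplus_{i=1}^r\pp/p^{k_i}\pp,\qquad
N=\begin{pmatrix}\mu_p&M\\0&1\end{pmatrix},\qquad
\nn=\begin{pmatrix}\pp&M\\0&0\end{pmatrix},$$
and put $N_m=N\cap(1+\nn^m)$. The following facts are immediate.
\begin{itemize}
\item $M^\Delta\cong A$, and every element of $N$ outside $M$ has order $p$.
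\item $p\nn^m\subset\nn^{m+1}$, $N_1=N$, $N_m=\pp^{m-1}M$ for $m\geq2$, and $N_{c+1}=1$.
\item $N_m/N_{m+1}$ is an $\Fp$-space of weight $m$, central in $N/N_{m+1}$.
\item $M[\pp]$ is central in $N$, of weight $0$ and of dimension $r$.
\end{itemize}
Let $f_1,\dots,f_r$ be a basis of $M[\pp]$, and let $f_i$ be the identity for $r<i\leq t+s$.

Let $x_1,\dots,x_r\in M$ lift a basis of $M/\pp M$. Put $x_{r+1}=\sum_{i\leq r} b_ix_i$, where the integers $b_i$ are prime to $p$ and $\sum b_i\not\equiv1\pmod p$. Put $x_j=0$ for $r+2\leq j\leq t+s$. The affine relation among $x_1,\dots,x_{r+2}$ involves all of them. Hence any $t-1$ of the points $x_1,\dots,x_t$ span $M/\pp M$ affinely. Set $g_j=\left(\begin{smallmatrix}\zeta&x_j\\0&1\end{smallmatrix}\right)$.

For a sequence $J=(j_1,\dots,j_m)$ of distinct elements of $[t]$, consider the iterated ring commutator
$$Z_J(X)=[X_{j_1},[X_{j_2},\dots,[X_{j_{m-1}},X_{j_m}]\dots]].$$
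Let $z_J\in N_m$ be the value of $1+Z_J$ at $X_j=g_j-1$. Then $z_J=g_{j_1}$ if $m=1$, and
\begin{equation}\label{eq:z}
z_J=(\zeta-1)^{m-1}(x_{j_m}-x_{j_{m-1}})\in M\qquad\text{if }m\geq2 .
\end{equation}

We refer to the indices $1,\dots,t+s$ as \emph{slots}. Let $\EE$ be the free pro-$p$ group on letters $e_j$ of weight $1$ ($j\leq t$) and letters $he_j$ ($h\in\Delta$, $t<j\leq t+s$). Put $B=\EE/\Phi(\EE)$. Let $B_0$ be the kernel of the equivariant surjection $B\to N/N_2$ sending $e_j$ to $g_j$. A \emph{specialization} is an equivariant homomorphism $\phi:\EE\to N$ lifting this surjection. Specializations exist by Lemma~\ref{lifting}, and they are onto.

The space $B_0$ has dimension $n$ in weight $1$ and dimension $s$ in every other weight. By the unit theorem, $\mathcal O_E^\times/p\subset W$ has dimension $n-1$ in weight $0$ and dimension $n$ in every other weight. Since $s\leq n-1$, we may fix an equivariant map
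$$\lambda:W\lra B_0\qquad\text{with}\qquad\lambda(\mathcal O_E^\times)=B_0 .$$
We take $\UU=\UU_0\sqcup\UU_1$, where $\UU_0$ is a basis of $\ker\lambda$.

\begin{define}\label{def:grid}
A \emph{grid} is a finite set $Y=Y_1\sqcup\dots\sqcup Y_{t+s}$ of marked primes, disjoint from $\Sigma$, such that for every $y\in Y_j$:
\begin{enumerate}
\item[(i)] $y$ is inert if $j\leq t$, and split if $j>t$;
\item[(ii)] $-(u/y)$ is the coefficient of $e_j$ in $\lambda(u)$, for all $u\in W$;
\item[(iii)] if $j>t$, the prime of $E$ below $y$ has class $\mathfrak c_{j-t}$ in $\Cl(E)$.
\end{enumerate}
\end{define}
For $j\leq t$, the form on $W$ prescribed in (ii) is admissible.

For $\yy=(y_j)\in\prod_jY_j$, let $\pi_\yy:\FF_Y\to\EE$ be the equivariant map which sends $\hat\tau_{y_j}$ to $e_j$ and kills the generators attached to all other marked primes. By (ii),
\begin{equation}\label{eq:linear}
\pi_\yy(w_u)\equiv\lambda(u)\pmod{\Phi(\EE)} .
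\end{equation}

\begin{thm}\label{solution}
There are a grid $Y$, avoiding any given finite set of primes of $F$, a point $\yy\in\prod_jY_j$ and a specialization $\phi$ such that
$$\phi\pi_\yy(w_u)=1\quad(u\in\UU),\qquad\phi\pi_\yy(\hat\sigma_{y_i})=f_i\quad(1\leq i\leq t+s).$$
\end{thm}
The proof occupies \S\ref{sec:solve1} and \S\ref{sec:primes}.

\subsection{Solving the relations - I}\label{sec:solve1}
Index the equations by $\RR=\UU\sqcup[t+s]$. The \emph{word} attached to $\varrho\in\RR$ is $w_u$ if $\varrho=u$, and $\hat\sigma_{y_i}$ if $\varrho=i$. Let $\epsilon(\yy,\phi)\in N^\RR$ have coordinates $\phi\pi_\yy(w_u)$ and $\phi\pi_\yy(\hat\sigma_{y_i})f_i^{-1}$.

We will push $\epsilon$ down a chain of normal subgroups of $N^\RR$. For $m=1,\dots,c$ we pass from $N_m^\RR$ to $N_{m+1}^\RR$ by lowering coordinates from $N_m$ to $N_{m+1}$, in this order:
\begin{itemize}
\item those in $\UU_0$, one at a time;
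\item those in $\UU_1$, all together;
\item the slots $t+s,t+s-1,\dots,1$, one at a time.
\end{itemize}

Some lowerings are automatic, in the sense that $\epsilon$ lies in the smaller group whenever it lies in the larger. This holds for $\varrho\in\UU$ and $m=1$, by (\ref{eq:linear}). By comparison of weights it also holds for $\varrho\in\UU_0$ of weight other than $m$, and for slots $\varrho\leq t$ when $p-1\nmid m$.

\begin{lemma}\label{units}
For $m\geq2$, the lowering of the coordinates in $\UU_1$ can be achieved by changing $\phi$ and keeping $\yy$.
\end{lemma}
\begin{proof}
The map $u\mapsto\phi\pi_\yy(w_u)$ extends to an equivariant linear map from the span of $\UU_1$ to $N_m/N_{m+1}$. As $\lambda$ is injective on this span, the map has the form $d\circ\lambda$ with $d:B\to N_m/N_{m+1}$ equivariant. The pointwise product $\phi\cdot d^{-1}:\EE\to N/N_{m+1}$ is an equivariant homomorphism. Lift it to a specialization. By (\ref{eq:linear}), all coordinates in $\UU$ now lie in $N_{m+1}$. The others remain in $N_m$.
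\end{proof}

Every remaining lowering, of a coordinate $\varrho$ at level $m$, is refined into steps of index $p$. By (\ref{eq:z}), the choice of the $x_j$ and the inequality $m\leq t-1$, we can arrange that the quotient at each step is generated by some $z_J$ in the coordinate $\varrho$, where $J$ has length $m$ and one of the following holds:
\begin{itemize}
\item (\emph{direct} case) $\varrho$ is a slot $\geq t$, and $J\subset[t-1]$;
\item (\emph{dual} case) $\varrho$ is a slot $<t$ or lies in $\UU_0$, and $m\geq2$, $j_m=t$, $\varrho\notin J$.
\end{itemize}
We call these steps \emph{tasks} and number them in the order in which they occur. For a task $\nu=(\varrho,J)$, put $T_\nu=J\cup\{\varrho\}$ if $\varrho$ is a slot, and $T_\nu=J$ otherwise.

\section{Grids of auxiliary primes}\label{sec:primes}

\subsection{Reduced algebras}\label{sec:reduced}
Let $I$ be a finite set of inert marked primes, each assigned to a slot. Let $\Al(I)$ be the associative $\Fp$-algebra generated by letters $X_y$ ($y\in I$), subject to two kinds of relations. The letters of each slot have sum zero, and a monomial containing two letters of one slot is zero. Thus the ideal $\fa_j$ generated by the letters of slot $j$ has square zero.

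Let $\HH(I)$ be the finite $p$-group generated by the elements $1+X_y$. It acts on $\Al(I)$ by conjugation. We let $\theta$ act by $X_y\mapsto\omega X_y$. For $I'\subset I$, killing the other letters gives a map $\Al(I)\to\Al(I')$. If $X\in\fa_i$ and $X'\in\fa_j$, the group commutator of $1+X$ and $1+X'$ is $1+[X,X']$.

For a sum $X$ of letters of one slot, put
$$D(X)=-\sum_{b\in\Fp^\times}b^{-1}\cdot(1+bX)\in\Fp[\HH(I)],$$
the sum being taken in the group ring. Then $D(0)=0$, $D(X)$ has weight $1$, and $D(X)$ acts on $\Al(I)$ as $X'\mapsto[X,X']$.

\begin{define}
A homomorphism $\rho:\GG\to\HH(I)$ is \emph{standard} if it is unramified outside $\Sigma\cup I$ and $\rho(\tau_y)$ is conjugate to $1+X_y$ for all $y\in I$.
\end{define}
A standard homomorphism is onto, and its projection to $\HH(I')$ is standard.

\begin{lemma}\label{extension}
Let $\rho':\GG\to\HH(I)$ be standard, let $L$ be the field it cuts out, and let $S\supset\Sigma\cup I$ be finite and $\Delta$-stable. Let $I'$ be a finite set of inert marked primes outside $S$ which split completely in $L/E$ and form a new slot. Fix $y_0\in I'$. Suppose that
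\begin{equation}\label{eq:difference}
(\alpha/y)-(\alpha/y_0)=\sum_v\eta_v(D_{v,y}\,\alpha)\qquad(\alpha\in L(S),\ y\in I'\smallsetminus\{y_0\}).
\end{equation}
Here $v$ runs over some primes of $\Omega$ which lie above distinct primes of $E$ in $S$ and split completely in $L/E$. Each $\eta_v$ is an $\Fp$-valued character of $E_v^\times$, or equivalently of $\GG_v$, unramified if $v\notin\Sigma$. Finally $D_{v,y}\in\Fp[\HH(I)]$.

Then $\rho'$ lifts to a standard $\rho:\GG\to\HH(I\cup I')$ such that
$$\rho(x)=1+\eta_v(x)\sum_{y\neq y_0}D_{v,y}X_y\qquad(x\in\GG_v)$$
for these $v$, and such that $\rho$ is conjugate to $\rho'$ on the decomposition groups at the other primes of $S$. If all $\eta_v$ vanish and $\rho'$ is equivariant, then $\rho$ may be taken equivariant.
\end{lemma}
\begin{proof}
For $y\neq y_0$ we claim that there is a character $\chi_y:\Gal(E(p)/L)\to\Fp$ with the following properties.
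\begin{itemize}
\item It is unramified outside $S$ and the two primes of $L$ below $y$ and $y_0$.
\item $\chi_y(\tau_y)=1$ and $\chi_y(\tau_{y_0})=-1$.
\item If $D_{v,y}=\sum_hn_hh$, then $\chi_y(h^{-1}xh)=n_h\eta_v(x)$ for $x\in\GG_v$.
\item It is locally trivial above the other primes of $S$.
\end{itemize}
By class field theory, such a character exists if the sum of the prescribed local characters vanishes on $L(S)$. This condition is (\ref{eq:difference}).

Let $\mathcal M$ be the $\HH(I)$-submodule of $\Al(I\cup I')$ generated by the new letters. Then $\mathcal M^2=0$ and $1+\mathcal M\subset\HH(I\cup I')$. Let $z:\GG\to\mathcal M$ be a cocycle representing $\sum_y\textup{cor}_{L/E}(\chi_yX_y)$. For $x$ fixing $L$,
$$z(x)=\sum_{y\neq y_0}\ \sum_{h\in\Gal(L/E)}\chi_y(h^{-1}xh)\,h\cdot X_y .$$
This gives $z(\tau_y)=X_y$ for all $y\in I'$, including $y_0$. It also gives the required values on each $\GG_v$, and shows that $z$ vanishes on inertia outside $S\cup I'$. At the other primes of $S$, the double coset formula shows that $z$ is locally a coboundary. Hence $\rho=(1+z)\rho'$ has the stated properties.

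For the last assertion, replace $z$ by its average over $\Delta$. This preserves $z(\tau_y)=X_y$, because $\tau_y$ and $X_y$ both have weight $1$.
\end{proof}

\subsection{Choosing the primes}\label{sec:choosing}
Suppose we are given, for each task $\nu$, an integer $l_\nu\geq1$ and a function $\xi_\nu:[l_\nu]^{T_\nu}\to\Fp$. They will be specified in \S\ref{sec:solve2}. We construct a grid in which $Y_j$ is indexed by $\prod_{\nu:\,j\in T_\nu}\{0,1,\dots,l_\nu\}$. Each prime of $Y_j$ thus has a \emph{$\nu$-coordinate} whenever $j\in T_\nu$. All primes come from Lemma~\ref{cebotarev}, so any finite set can be avoided.

\subsubsection{The slots $j<t$}
We construct $Y_j$ inductively, together with an equivariant standard homomorphism to $\HH(Y_1\cup\dots\cup Y_j)$. Let $L$ be the field cut out at the previous stage, and let $S=\Sigma\cup Y_1\cup\dots\cup Y_{j-1}$. Extend the form in Definition~\ref{def:grid}(ii) to an admissible form on $L(S)$. Give all primes of $Y_j$ this same Frobenius element in $L^\sharp$. Lemma~\ref{extension} then applies with all $\eta_v=0$.

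We obtain an equivariant standard map
$$\rho:\GG\lra\HH:=\HH(Y_1\cup\dots\cup Y_{t-1}),$$
trivial on the decomposition groups at $\Sigma$, such that
\begin{equation}\label{eq:decomp}
\rho(\GG_y)\subset1+\fa_j\qquad(y\in Y_j,\ j<t).
\end{equation}
Let $H$ be the field it cuts out. From now on $S=\Sigma\cup Y_1\cup\dots\cup Y_{t-1}$. For $j<t$ in $T_\nu$ and $b\in[l_\nu]$, let $X(j,\nu,b)$ be the sum of the $X_y$ over the $y\in Y_j$ with $\nu$-coordinate $b$.

\subsubsection{Elements attached to tasks}
In the sums below, $a$ runs over $[l_\nu]^{T_\nu}$, so they are empty when $b=0$. For a direct task $\nu=(i,J)$, put
$$\beta_\nu(b)=1+\sum_{a:\,a_i=b}\xi_\nu(a)\,Z_J\big((X(j,\nu,a_j))_{j\in J}\big).$$
This is a product of iterated group commutators of the elements $1+X(j,\nu,a_j)$, so it lies in $\HH$. If $i=t$ then $p-1\mid m$, and $\beta_\nu(b)$ has weight $0$.

For a dual task $\nu=(\varrho,J)$, put
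$$D_\nu(a)=D(X(j_1,\nu,a_{j_1}))\cdots D(X(j_{m-1},\nu,a_{j_{m-1}})),$$
and define a linear form $\eta_a$ on $H^\times/p$ as follows.
\begin{itemize}
\item Suppose $\varrho=i$ is a slot. Let $H_i\subset H$ be the fixed field of $\HH\cap(1+\fa_i)$. By (\ref{eq:decomp}), $Y_i$ splits completely in $H_i/E$. On $H_i^\times/p$, take the sum of the valuations at those $y\in Y_i$ whose $\nu$-coordinate is $a_i$. This form is $\Delta$-invariant. By Lemma~\ref{kummer} it extends to a $\Delta$-invariant form $\eta_a$ on $H^\times/p$.
\item Suppose $\varrho=u\in\UU_0$, so that $u$ has weight $m$. Let $v$ run over the $\Delta$-conjugates of the marked primes in $\Sigma$. Choose a form $\eta=\sum_v\eta_v$ on $\prod_vE_v^\times/p$ such that $\eta\circ\theta=\omega^m\eta$, $\eta(u)=-1$, and $\eta$ vanishes on the rest of $\UU$. Since $\Sigma$ splits completely in $H$, this defines a form $\eta_a=\eta$ on $H^\times/p$.
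\end{itemize}
In both cases $\eta_a\circ\theta=\omega^m\eta_a$. As $D_\nu(a)$ has weight $m-1$, the form
$$\kappa_\nu(b):\ \alpha\longmapsto\sum_{a:\,a_t=b}\xi_\nu(a)\,\eta_a(D_\nu(a)\alpha)$$
on $H(S)$ is admissible. It vanishes on $W$ because $m\geq2$.

\subsubsection{The slots $j\geq t$}
Let $(b_\nu)$ be an index for $Y_j$. Let $\beta\in\HH$ be the product of the $\beta_\nu(b_\nu)$ over the direct tasks with $\varrho=j$.

Suppose $j=t$. By Lemma~\ref{lifting} and (\ref{eq:kummer}), $\beta$ has a lift $\tilde\beta\in\Gal(H^\sharp/E(\mu_p))$ of weight $0$ which acts on $W^{1/p}$ as Definition~\ref{def:grid}(ii) requires. We choose $\tilde\beta$ to depend only on $\beta$. We then choose an inert marked prime whose Frobenius element in $H^\sharp$ is the product of $\tilde\beta$ and $\sum_{\nu\text{ dual}}\kappa_\nu(b_\nu)$.

Suppose $j>t$. We choose a split marked prime $y$ which satisfies Definition~\ref{def:grid} and has $\rho(\sigma_y)=\beta$. These conditions are compatible. Indeed $H$ meets the Hilbert $p$-class field of $E$ only in $E$, since $\Sigma$ splits in $H$ and generates $\Cl(E)$. The condition on $W^{1/p}$ is independent of the other two by Lemma~\ref{kummer}.

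This completes the grid. A choice of $a^\nu\in[l_\nu]^{T_\nu}$ for every task $\nu$ determines a point $\yy$, in which $y_j$ has $\nu$-coordinate $a^\nu_j$.

\subsection{Varying one coordinate}
Fix a task $\nu=(\varrho,J)$ at level $m$, and fix $a^{\nu'}$ for all $\nu'\neq\nu$. We drop $\nu$ from $T_\nu$, $l_\nu$, $\xi_\nu$ and $a^\nu$, and write $\yy(a)$ for the resulting point. For $j\in T$ and $0\leq b\leq l$, let $y_j(b)$ be the prime with $\nu$-coordinate $b$ and the fixed other coordinates. For $U\subset T\cap[t]$, put
$$I_U=\{y_j(b):j\in U,\ 0\leq b\leq l\},\qquad I_{U,a}=\{y_j(0),\,y_j(a_j):j\in U\}.$$
The algebra $\Al(I_{U,a})$ has a basis consisting of the monomials without repetition in the letters $X_j:=X_{y_j(a_j)}=-X_{y_j(0)}$. We thereby identify it with an algebra $\Al_U$ independent of $a$.

Call $\varrho'\in\RR$ \emph{critical} in the following two cases:
\begin{itemize}
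\item $\varrho'$ is a slot in $T$, equal to $\varrho$ if $\nu$ is direct. We put $U=T\smallsetminus\{\varrho'\}$.
\item $\varrho$ and $\varrho'$ both lie in $\UU_0$. We put $U=T$.
\end{itemize}
Let $\delta=1$ if $\varrho'=\varrho$, and $\delta=0$ otherwise.

\begin{prop}\label{values}
Let $\varrho'$ be critical. There is a homomorphism $\rho_U:\FF_Y\to\HH(I_U)$, independent of $a$, with the following properties.
\begin{enumerate}
\item[(i)] It sends $\hat\tau_y$ to a conjugate of $1+X_y$ for $y\in I_U$, and kills the other generators.
\item[(ii)] For every $a$, its projection $\rho_a$ to $\HH(I_{U,a})$ sends the word attached to $\varrho'$ at $\yy(a)$ to $1+\delta\xi(a)Z_J$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\rho'$ be the projection of $\rho$ to $\HH(I_{U\smallsetminus\{t\}})$, and let $L$ be the field it cuts out. This projection sends $X(j,\nu,b)$ to $X_{y_j(b)}$ if $j\in U$, and to $0$ if $j\notin U$. It kills every $X(j,\nu',b)$ with $\nu'\neq\nu$, since such a sum contains either all or none of the surviving letters of its slot. So it sends $\beta_{\nu'}(b)$ to $1$ for $\nu'\neq\nu$.

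If $\varrho'$ is a slot $\geq t$, then $t\notin U$. We take $\rho_U=\rho'$, and (ii) follows from the choice of Frobenius elements in $Y_{\varrho'}$.

In the other cases $\nu$ is dual and $t\in U$. The primes $y_t(b)$ then split completely in $L/E$. They were chosen using the same $\tilde\beta$, so
$$(\alpha/y_t(b))-(\alpha/y_t(0))=\kappa_\nu(b)(\alpha)\qquad(\alpha\in L(S)).$$
We apply Lemma~\ref{extension} with $I'=I_{\{t\}}$. Note that $D_\nu(a)X_t=Z_J$ in $\Al_J$.

If $\varrho'\in J$, then $D_\nu(a)$ acts on $L^\times/p$ through a product with a factor $D(0)$. So we may take all $\eta_v=0$. By (\ref{eq:decomp}), $\rho'$ is trivial on $\GG_y$ for $y\in Y_{\varrho'}$, and hence so is its lift. This lift is $\rho_U$.

If $\varrho'=\varrho$ is a slot $i$, we let $v$ run over the marked primes in $Y_i$ and take $\eta_v$ to be the valuation. The lift, projected to $\Al(I_{U,a})$, sends $\sigma_{y_i(a_i)}$ to $1+\xi(a)Z_J$. Again this lift is $\rho_U$.

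If $\varrho=u$ and $\varrho'=u'$ lie in $\UU_0$, we use the characters $\eta_v$ at $\Sigma$. The lift, projected to $\Al(I_{U,a})$, sends $x\in\GG_v$ to the central element $1+\eta_v(x)\xi(a)Z_J$. Let $\rho_U$ agree with the lift on the generators at $Y$ and be trivial on those at $\Sigma$. Since the lift kills $w_{u'}$,
$$\rho_a(w_{u'})\cdot\big(1+\eta(u')\xi(a)Z_J\big)=1 .$$
As $\eta(u')=-\delta$, this is (ii).
\end{proof}

A \emph{face function} on $[l]^T$ is a function which does not depend on $a_j$ for at least one $j\in T$. We call a function \emph{controlled} if its value is determined by the values of a bounded number of face functions, each taking a bounded number of values. The bounds may depend on $p$, $N$, $t$, $s$ and $\Sigma$. They may not depend on any $l_{\nu'}$ or $\xi_{\nu'}$, or on the grid.

Let $\NN\supset\NN'$ be the two groups of the chain which form the task $\nu$. Regard $z_J$ as an element of $N^\RR$ supported in the coordinate $\varrho$.

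\begin{prop}\label{variation}
There is a controlled function $\gamma$ such that, whenever $\gamma(a)=\gamma(a')$, we have
$$\epsilon(\yy(a),\phi)\equiv\epsilon(\yy(a'),\phi)\cdot z_J^{\,\xi(a)-\xi(a')}\pmod{\NN'}$$
for every specialization $\phi$.
\end{prop}
\begin{proof}
Fix $\varrho'\in\RR$, and let $w(a)\in\FF_Y$ be its word. Put $m'=m$ if $\varrho'$ equals or precedes $\varrho$ in the order of \S\ref{sec:solve1}, and $m'=m-1$ otherwise. It is enough to compute $\phi\pi_{\yy(a)}(w(a))$ modulo $\nn^{m'+1}$.

To do so, take the Magnus expansion of $\pi_{\yy(a)}(w(a))$ over $\ZZ_p$, in the variables $e-1$ with $e$ a letter, and substitute $\phi(e)-1\in\nn$. Only the coefficients of degree at most $m'$ matter, and only modulo $p^c$. Those of degree $m'$ matter only modulo $p$.

Each of these coefficients is a Magnus coefficient of $w(a)$. It depends on $a_j$ only if $j=\varrho'$ or the slot $j$ occurs in the monomial. Counting slots shows that it is a face function, unless $\varrho'$ is critical, $|U|=m'$, and the monomial contains each $e_j-1$ with $j\in U$ exactly once. For a direct task we use here that $\varrho$ is the largest element of $T$, so the other slots of $T$ have $m'=m-1$.

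In the remaining case, let $C(a)\in\Al_U$ be the sum of these exceptional terms modulo $p$, with $e_j-1$ replaced by $X_j$. The value of $Z_J$ at the $\phi(e_j)-1$ is congruent to $z_J-1$ modulo $\nn^{m+1}$. So it suffices to show that $C(a)-\delta\xi(a)Z_J$ is controlled.

We evaluate $\rho_a(w(a))=1+\delta\xi(a)Z_J$ using the Magnus expansion of $w(a)$. By Proposition~\ref{values}(i), the elements $\rho_a(\hat\tau_{y_j(a_j)})-1$ and $\rho_a(\hat\tau_{y_j(0)})-1$ lie in $\fa_j$, with linear parts $X_j$ and $-X_j$. The generators attached to primes outside $I_{U,a}$ map to $1$. Hence a monomial contributes only if it uses primes of $I_{U,a}$, at most one from each slot.

The monomials which use all the $y_j(a_j)$, $j\in U$, contribute exactly $C(a)$. The coefficient of any other contributing monomial is a face function. It remains to see that the value of such a monomial under $\rho_a$ is controlled.

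If $\varrho'$ is a slot, this is clear, because $\rho_a$ does not depend on $a_{\varrho'}$.

Suppose $\varrho'\in\UU_0$. The coefficients of degree one vanish modulo $p$, by (\ref{eq:linear}). The value of a monomial of degree at least two depends only on the $\rho_a(\hat\tau_y)$ modulo terms of degree $|U|$. It is therefore determined by their images in the algebras $\Al_{U\smallsetminus\{j\}}$, $j\in U$. The image in $\Al_{U\smallsetminus\{j\}}$ does not depend on $a_j$, because $\rho_U$ does not depend on $a$. This completes the proof.
\end{proof}

\subsection{Solving the relations - II}\label{sec:solve2}
\begin{proof}[Proof of Theorem~\ref{solution}]
There is a constant $K_0$ such that every function $\gamma$ in Proposition~\ref{variation} is determined by functions $\gamma_j$ ($j\in T_\nu$), where $\gamma_j$ takes at most $K_0$ values and does not depend on $a_j$. For $\nu=1,2,\dots$ in turn, put $Q_\nu=\prod_{\nu'<\nu}l_{\nu'}^{|T_{\nu'}|}$. Let $l_\nu$ and $\xi_\nu$ be given by Lemma~\ref{cylinder}, with $T=T_\nu$ and $K=K_0^{Q_\nu}$. Now construct the grid as in \S\ref{sec:choosing}.

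We prove the following by descending the chain. \emph{Let $\NN$ be a group of the chain. For all values of the $a^\nu$ attached to the tasks below $\NN$, there are values of the other $a^\nu$, and a specialization $\phi$, such that $\epsilon(\yy,\phi)\in\NN$.}

This is trivial for $\NN=N^\RR$. It persists through the automatic lowerings and through those of Lemma~\ref{units}. So let $\NN\supset\NN'$ be a task $\nu$, and fix the coordinates of the later tasks.

There are $Q_\nu$ choices for the coordinates of the earlier tasks, and each gives a function $\gamma$ as in Proposition~\ref{variation}. By the choice of $\xi_\nu$, there are $a^{(0)},\dots,a^{(p-1)}\in[l_\nu]^{T_\nu}$, with $\xi_\nu(a^{(b)})=b$, on which all these functions are constant.

Apply the induction hypothesis with $a^\nu=a^{(0)}$. This gives earlier coordinates and a specialization with $\epsilon\in\NN$. Replacing $a^{(0)}$ by $a^{(b)}$ multiplies $\epsilon$ by $z_J^b$ modulo $\NN'$. Since $z_J$ generates $\NN/\NN'$, some $b$ gives $\epsilon\in\NN'$.

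The last group of the chain is trivial, and the theorem follows.
\end{proof}

\section{Applications to class groups}\label{sec:applications}

\begin{thm}\label{main}
Let $F$, $E$ and $s$ satisfy \textup{(1)--(3)}, and suppose $r+n-s\geq(p-1)k$. Then there are infinitely many totally real extensions $K/F$ of degree $p$ with $\Cl(K)\cong A$.
\end{thm}
\begin{proof}
Take $Y$, $\yy$ and $\phi$ as in Theorem~\ref{solution}. The map $\phi\pi_\yy$ kills the tame relation at each $y_j$, because $\phi(e_j)$ has order $p$ and $f_j$ is central. It kills the other tame relations because it kills the corresponding $\hat\tau_y$. By Proposition~\ref{presentation}, it induces an equivariant surjection $P\to N$.

We obtain a Galois extension $\tilde L/F$ with group $N\rtimes\Delta$. It is totally real, since it is Galois of odd degree over $E$. Let $L$ and $K$ be the fixed fields of $M$ and $M\rtimes\Delta$, and put $G=\Gal(L/E)$. Then $[K:F]=|G|=p$ and $L=KE$. The primes ramified in $L/E$ are those below the $y_j$ and their conjugates. Their inertia groups in $N$ meet $M$ trivially, so $\tilde L/L$ is unramified.

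The Artin map and the norm give a homomorphism
$$\Psi:\Cl(L)\lra M\times\Cl(E),$$
equivariant for $G\rtimes\Delta$, whose first component is onto. We show that $\Psi$ is injective.

By Hasse's norm theorem, a unit of $E$ is a norm from $L$ exactly when it is a $p$-th power residue at every ramified prime. By Definition~\ref{def:grid}(ii), this means that it lies in $\ker\lambda$. So the norms have index $|B_0|$ in $\mathcal O_E^\times$. There are $\dim B$ ramified primes, and Chevalley's formula \cite[Chapter 13, Lemma 4.1]{lang} gives
$$|\Cl(L)^G|=|\Cl(E)|\cdot\frac{|B|}{p\,|B_0|}=p^r\,|\Cl(E)| .$$

The classes of the ramified primes of $L$ lie in $\Cl(L)^G$. For $j\leq t$, the prime below $y_j$ maps under $\Psi$ to $(f_j,0)$, since its norm to $E$ comes from $F$ and $\Cl(F)=0$. For $j>t$ it maps to $(0,\mathfrak c_{j-t})$. Hence $\Psi(\Cl(L)^G)$ contains $M[\pp]\times\Cl(E)$, which has order $p^r|\Cl(E)|$.

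It follows that $\Psi$ is injective on $\Cl(L)^G$. Thus $\ker\Psi$ is a $p$-group with no non-zero $G$-invariant element, and so it is trivial.

Finally we take $\Delta$-invariants. As $|\Delta|$ is prime to $p$, we have $\Cl(L)^\Delta=\Cl(K)$ and $\Cl(E)^\Delta=\Cl(F)=0$, and the first component of $\Psi$ remains onto. Therefore $\Cl(K)\cong M^\Delta\cong A$. There are infinitely many such $K$ because the grid can avoid any finite set of primes.
\end{proof}

\begin{proof}[Proof of Theorem A]
Choose a prime $q\equiv1\pmod{2(p-1)}$, and let $E_0$ be the subfield of $\QQ(\mu_q)^+$ of degree $p-1$. For a power $n$ of $p$, let $F$ be the layer of degree $n$ of the cyclotomic $\ZZ_p$-extension of $\QQ$, and put $E=E_0F$. Then (1) holds by \cite[Theorem 10.4]{washington}, and (2) is clear.

The $\mu$-invariant of the cyclotomic $\ZZ_p$-extension of $E_0$ vanishes, by the theorem of Ferrero and Washington \cite{fw}. So the rank of $\Cl(E)$ is bounded by an integer $s$ independent of $n$ \cite[Proposition 13.23]{washington}. Take for $n$ the least power of $p$ with
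$$n\geq s+\max\{1,(p-1)k-r\}.$$
Then Theorem~\ref{main} applies and gives fields of degree $pn$. We may take $C_p=p^2(s+1)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Apply Theorem~\ref{main} with $F=\QQ$, $s=0$ and $E$ the given cyclic field.

It remains to exhibit $E$ when $p\leq37$. Miller \cite{miller} proved that $\QQ(\mu_q)^+$ has class number one for every prime $q\leq151$. The same then holds for its subfields, because $q$ is totally ramified. So we only need a prime $q\leq151$ with $q\equiv1\pmod{2(p-1)}$:
$$\begin{array}{c|ccccccccccc}
p&3&5&7&11&13&17&19&23&29&31&37\\\hline
q&5&17&13&41&73&97&37&89&113&61&73
\end{array}$$
We take for $E$ the subfield of $\QQ(\mu_q)^+$ of degree $p-1$.
\end{proof}

\appendix
\section{Random functions and cylinder intersections}
The following lemma is a weak form of the standard fact that a random function has small discrepancy on cylinder intersections; compare \cite{bns} and \cite{smith1}.

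\begin{lemma}\label{cylinder}
Let $T$ be a non-empty finite set and let $K\geq1$. There are an integer $l$ and a function $\xi:[l]^T\to\Fp$ with the following property. If $\gamma_j:[l]^T\to[K]$ \textup{(}$j\in T$\textup{)} are functions such that $\gamma_j$ does not depend on the $j$-th coordinate, then $\xi$ takes every value on some fibre of $(\gamma_j)_{j\in T}$.
\end{lemma}
\begin{proof}
Put $d=|T|$. Some fibre has at least $K^{-d}l^d$ elements. A fibre is an intersection of $d$ sets, each pulled back from $[l]^{d-1}$. So at most $2^{dl^{d-1}}$ sets can occur as fibres.

Choose $\xi$ uniformly at random. The probability that it omits a value on one of these sets having at least $K^{-d}l^d$ elements is at most
$$p\cdot2^{dl^{d-1}}(1-1/p)^{K^{-d}l^d}.$$
This is less than $1$ for large $l$.
\end{proof}

\end{document}
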